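# Reconstruction of surfaces from their derived categories of $\mathcal D$-modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth projective complex surface $X$, we prove that the bounded derived category of coherent $\mathcal D_X$-modules determines $X$ among smooth projective varieties. This settles a conjecture of Orlov for projective surfaces. In contrast with the case of coherent sheaves, there are no exceptions. The dimension bound is optimal. The proof reduces an equivalence modulo $p$, where it becomes a twisted Fourier–Mukai equivalence of cotangent bundles.

**Contents.** 1. Introduction. 2. Kernels and their $p$-supports. 3. The pointwise case. 4. The non-pointwise case. 5. Consequences. Appendix A. Degrees of $p$-supports.

## 1. Introduction

Let $X$ be a smooth projective complex variety. If $K_X$ or $-K_X$ is ample, then the derived category of coherent sheaves determines $X$ [BO]. For other varieties it may not. One can ask the same question for $\mathbf D(X)$, the bounded derived category of coherent $\mathcal D_X$-modules. In this paper we answer it for all surfaces. We first give some context and then state the results.

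*Coherent sheaves on surfaces.* The Fourier–Mukai partners of surfaces were described by Bridgeland–Maciocia [BM] and Kawamata [Kaw]. Non-isomorphic partners occur among abelian, K3 and elliptic surfaces.

*Orlov's conjecture.* Orlov conjectured that smooth varieties with equivalent categories $\mathbf D$ are isomorphic; see [Fav, §1]. Arinkin proved this when both varieties are abelian; the proof appears in [Fav]. We know of no other class of projective surfaces for which it has been established. In dimension at least three, the classical Radon transform gives counterexamples, which we recall in §5.

*Reduction modulo $p$.* In characteristic $p$, crystalline differential operators form an Azumaya algebra on the cotangent bundle [BMR]. Following Belov-Kanel and Kontsevich [BK], Tikaradze [Tik] used this to show that smooth affine varieties with Morita equivalent rings of differential operators have isomorphic cotangent bundles.

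*The projective case.* The cotangent bundle of a projective variety contains complete subvarieties, and this causes two difficulties. First, a derived equivalence modulo $p$ may send no point to a point. We call it *pointwise* if it does. Second, a pointwise equivalence yields only a birational map of cotangent bundles.

Our main result is the following.

**Theorem 1.1 (Reconstruction: Theorem 4.5).** *Let $X$ be a smooth projective complex surface and $Y$ a smooth projective complex variety. If there is a $\mathbb C$-linear exact equivalence $\mathbf D(X)\simeq\mathbf D(Y)$, then $X\cong Y$.*

The next two results deal with the two difficulties.

**Theorem 1.2 (Exceptional surfaces: Proposition 4.1).** *If the equivalence is not pointwise for a dense set of reductions, then $X$ is a minimal surface of Euler number zero. More precisely, it is abelian, bielliptic, of Kodaira dimension one, or a $\mathbb P^1$-bundle over an elliptic curve with $-K_X$ nef.*

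**Theorem 1.3 (Cotangent bundles: Proposition 3.2).** *Let $X,Y$ be smooth projective complex surfaces. If there is a birational map $T^*X\dashrightarrow T^*Y$ whose graph is proper over both sides, then $X\cong Y$.*

Non-pointwise equivalences do occur on exceptional surfaces. To control them, we use that Frobenius pullback multiplies degrees by $p$, whereas the numerical action of the equivalence does not depend on $p$. For most exceptional surfaces, this forces the equivalence to become pointwise after composition with a convolution. Two families of elliptic ruled surfaces remain. We treat them through the Kummer and Artin–Schreier covers that trivialize them modulo $p$.

### 1.1. Notation

**1.1.1. Geometry.** Varieties are irreducible. We write $e(X)$ for the Euler number. A *ruling* is a morphism onto a curve with general fiber $\mathbb P^1$. We identify $X$ with the zero section of $T^*X$.

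For a surface $X$, let $\pi_X:P_X\to X$ be the bundle of lines in $T^*X$, and put $\zeta=c_1(\mathcal O(1))$. For a divisor $\ell$ on $X$ we have
$$K_{P_X}=-2\zeta,\qquad \zeta^2\cdot\pi_X^*\ell=-K_X\cdot\ell,\qquad \zeta^3=K_X^2-e(X).\tag{1}$$

**1.1.2. Correspondences.** A closed subset $\Gamma\subset M\times N$ is *biproper* if it is proper over $M$ and over $N$. A birational map is biproper if the closure of its graph is. We write $\Gamma^t$ for the transpose, and $\Gamma(Z)\subset N$ for the image of $Z\subset M$. Biproper correspondences are closed under composition, and they send complete subsets to complete subsets.

**1.1.3. Modules.** Over any base, $\mathcal D$ denotes crystalline differential operators. We put $\operatorname{Ind}\mathcal F=\mathcal D\otimes_{\mathcal O}\mathcal F$.

## 2. Kernels and their $p$-supports

Let $X,Y$ be as in Theorem 1.1.

### 2.1. Kernels

The bounded derived category of an abelian category has a unique dg enhancement [CNS]. We may therefore choose a dg equivalence $\Phi:\mathbf D(X)\to\mathbf D(Y)$. It extends to the unbounded derived categories of quasi-coherent $\mathcal D$-modules, whose compact objects form $\mathbf D(X)$ and $\mathbf D(Y)$. By derived Morita theory [Toë], $\Phi$ is given by a complex $\mathcal K$ of $\mathcal D_X^{op}\boxtimes\mathcal D_Y$-modules. Let $\mathcal K'$ be the kernel of $\Phi^{-1}$.

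**Lemma 2.1.** *The varieties $X,Y$ have the same Betti numbers; in particular, $Y$ is a surface. The complex $\mathcal K$ is bounded, and its cohomology sheaves are coherent both over $\mathcal O_X\boxtimes\mathcal D_Y$ and over $\mathcal D_X^{op}\boxtimes\mathcal O_Y$.*

*Proof.* By Kashiwara's equivalence for the diagonal, the Hochschild cohomology of $\mathbf D(X)$ is $H^*(X,\mathbb C)$. This gives the first assertion.

As an $\mathcal O_X\boxtimes\mathcal D_Y$-module, $\mathcal K$ is the image of $\mathcal O_\Delta$ under $\mathrm{id}\boxtimes(\Phi\circ\operatorname{Ind})$. This functor preserves compact objects, and $\mathcal O_\Delta$ is compact because $X$ is smooth. This gives boundedness and the first coherence property. The complex $\mathcal K$ also defines an equivalence from right $\mathcal D_Y$-modules to right $\mathcal D_X$-modules, which gives the second. ∎

### 2.2. Reduction modulo $p$

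**2.2.1. Spreading out.** The varieties $X,Y$ and the perfect complexes $\mathcal K,\mathcal K'$ descend to $S=\operatorname{Spec}R$, where $R\subset\mathbb C$ is finitely generated and smooth over $\mathbb Z$. To *shrink* $S$ means to enlarge $R$. We do so whenever finitely many further data have to be spread out.

The coherence properties in Lemma 2.1 are expressed locally by finitely many equations, so we may assume that they hold over $S$. We may also assume that the cohomology sheaves are $S$-flat. The two compositions of the kernels then have bounded coherent cohomology. After shrinking, they are isomorphic to the diagonal bimodules.

By a *point $s$ of $S$* we always mean an $\mathbb F_p$-point with $p\ge7$. These points are dense, by Chebotarev's theorem. We write $X_s,Y_s$ for the fibers over $k=\overline{\mathbb F}_p$ and identify them with their Frobenius twists. We obtain an equivalence $\Phi_s:\mathbf D(X_s)\to\mathbf D(Y_s)$.

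**2.2.2. The $p$-support.** Put $M=T^*X_s$ and $N=T^*Y_s$. By [BMR, Thm. 2.2.3], $\mathcal D_{X_s}$ is an Azumaya algebra of degree $p^2$ on $M$. Let $\mathcal V_x$ be its simple module at a closed point $x\in M$. We use the same notation on $N$. Let $\Gamma\subset M\times N$ be the support of $\mathcal K_s$, so that $\Gamma(x)$ is the support of $\Phi_s\mathcal V_x$.

**Lemma 2.2.** *The set $\Gamma$ is biproper, and $\Gamma^t$ is the support of $\mathcal K'_s$. All the sets $\Gamma(x)$ and $\Gamma^t(y)$ are nonempty and connected.*

*Proof.* The coherence properties say that $\Gamma$ is finite over $X_s\times N$ and over $M\times Y_s$. Hence it is biproper. The second claim follows from
$$R\mathrm{Hom}(\Phi_s\mathcal V_x,\mathcal V_y)=R\mathrm{Hom}(\mathcal V_x,\Phi_s^{-1}\mathcal V_y).$$
The last claim follows from $\mathrm{End}(\mathcal V_x)=\mathrm{End}(\mathcal V_y)=k$. ∎

**Definition 2.3.** We say that $\Phi$ is *pointwise at $s$* if $\Gamma(x)$ is finite for some $x$.

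In that case $\Gamma(x)$ is a single point $y$. An object supported at $y$, with endomorphism ring $k$ and no negative self-extensions, is a shift of $\mathcal V_y$ [Huy, Lem. 4.5]. Hence $\Phi_s\mathcal V_x$ is a shift of $\mathcal V_y$, and $\Phi^{-1}$ is also pointwise at $s$.

### 2.3. Linearity

Open subsets $M_0\subset M$ and $N_0\subset N$ *match* if $\Gamma\cap(M_0\times N)=\Gamma\cap(M\times N_0)$.

**Lemma 2.4.** *On matching open subsets, $\Phi_s$ restricts to an equivalence. It induces an isomorphism $\mathcal O(M_0)\cong\mathcal O(N_0)$, under which corresponding functions agree on $\Gamma$. The restricted dg equivalence is linear over this ring.*

*Proof.* By Lemma 2.2, the restricted kernels are mutually inverse. The Hochschild cohomology of the category on $M_0$ is $\mathcal O(M_0)$ in degree zero and vanishes in negative degrees. This gives the isomorphism. Corresponding functions act in the same way on the kernel, so they agree on $\Gamma$.

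A linear structure over a commutative ring is an $E_2$-map from that ring to the Hochschild cochains [Lur, §D.1]. In the absence of negative cohomology, such a map is determined by its effect on $HH^0$. This proves the last claim. ∎

### 2.4. Numerical classes

Put $\Lambda(X)=\mathbb Q\oplus\mathrm{NS}(X)_{\mathbb Q}\oplus\mathbb Q$ and $\mathrm{pt}=(0,0,1)$. An object $\mathcal P\in\mathbf D(X_s)$ with complete support in $M$ has $\mathcal O_{X_s}$-coherent cohomology. Define
$$v(\mathcal P)=(\operatorname{rk}\mathcal P,\ c_1(\mathcal P),\ \chi(X_s,\mathcal P))\in\Lambda(X),$$
where $c_1$ is recorded through its intersection numbers with $\mathrm{NS}(X)$. For example, $v(\mathcal V_x)=p^2\,\mathrm{pt}$.

**Lemma 2.5.** *After shrinking $S$, there is a linear map $\alpha:\Lambda(X)\to\Lambda(Y)$, independent of $s$, such that $v(\Phi_s\mathcal P)=\alpha\, v(\mathcal P)$. The same formula holds over algebraically closed extensions of $k$.*

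*Proof.* By Riemann–Roch, $v(\Phi_s\mathcal P)$ is a fixed linear function of the numbers $\chi(\operatorname{Ind}L_i,\Phi_s\mathcal P)$, for finitely many line bundles $L_i$ on $Y$. By Spencer resolutions, $\Phi^{-1}\operatorname{Ind}L_i$ is a finite iterated extension of shifts of modules $\operatorname{Ind}\mathcal F$, with $\mathcal F$ a vector bundle on $X$. Spread out these extensions. Each $\chi(\operatorname{Ind}\mathcal F,\mathcal P)=\chi(\mathcal F^\vee\otimes\mathcal P)$ is a fixed linear function of $v(\mathcal P)$. ∎

## 3. The pointwise case

### 3.1. Biproper maps of cotangent bundles

In this subsection we work over $\mathbb C$. We use the negativity lemma [KM, Lem. 3.39]: if $a$ is a proper birational morphism of normal varieties, $-E$ is $a$-nef and $a_*E\ge0$, then $E\ge0$.

**Lemma 3.1.** *Let $f:M\dashrightarrow N$ be a biproper birational map of smooth quasi-projective varieties with trivial canonical bundles. Then $f$ is an isomorphism in codimension one. If it identifies an ample line bundle $L$ with an ample line bundle $H$, then it is an isomorphism.*

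*Proof.* Let $a:W\to M$ and $b:W\to N$ resolve the graph. The divisor $K_{W/M}-K_{W/N}$ is principal and has effective image under $b$. It is therefore effective, and by symmetry it is zero. Thus $a$ and $b$ have the same exceptional divisors.

Write $a^*L-b^*H\sim E$ with $E$ exceptional. Then $E$ is $b$-nef and $-E$ is $a$-nef, so $E=0$. Hence $a$ and $b$ contract the same curves, and $f$ is an isomorphism. ∎

**Proposition 3.2.** *Let $X,Y$ be smooth projective surfaces. If there is a biproper birational map $f:M=T^*X\dashrightarrow N=T^*Y$, then $X\cong Y$.*

*Proof.* **Step 1: we may assume that $f$ is $\mathbb G_m$-equivariant.** Transport the scaling action on $M$ to a biproper birational self-map $(t,y)\mapsto(t,ftf^{-1}y)$ of $\mathbb G_m\times N$. Every line bundle on $M$ comes from $X$, so this map preserves the pullback of an ample line bundle on $N$. By Lemma 3.1, the transported action on $N$ is regular.

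Let $W$ be the closure of the graph of $f$. By biproperness, a point of $W$ has a limit as $t\to0$, or as $t\to\infty$, exactly when either of its projections does. So all points of $N$ have limits as $t\to0$, and the fixed components $Y_i\subset N$ are complete.

The symplectic form of $M$ extends to a symplectic form of weight one on $N$. The tangent weights at a fixed point are therefore symmetric under $w\mapsto1-w$, and exactly two of them are positive. By [Bia], $N$ is a disjoint union of $\mathbb A^2$-bundles over the $Y_i$. It is also an $\mathbb A^2$-bundle over $Y$. Hence the Hodge polynomial of $Y$ is the sum of those of the $Y_i$. Comparing constant terms shows that there is only one fixed component $Y_1$.

It follows that $Y_1$ is a surface with tangent weights $0,0,1,1$. Thus $N$ is equivariantly isomorphic to the normal bundle of $Y_1$, which is $T^*Y_1$. The composition $Y_1\to N\to Y$ is finite and is a homotopy equivalence, so it is an isomorphism. We replace $Y$ by $Y_1$.

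**Step 2: $f$ induces an isomorphism $P_X\cong P_Y$.** The two zero sections have the same preimage in $W$, namely the set of points with a limit as $t\to\infty$. Let $W^\circ$ be its complement. The variety $W^\circ/\mathbb G_m$ is proper and birational over both $P_X$ and $P_Y$. The two tautological $\mathbb G_m$-torsors both pull back to $W^\circ$. By (1), the map $P_X\dashrightarrow P_Y$ is crepant.

A crepant birational map of smooth projective threefolds is a composition of flops [Kaw, Thm. 4.6]. It therefore suffices to show that $P_X$ has no flopping contraction.

Such a contraction contracts finitely many curves. They are rational and have $\zeta$-degree zero, so the normalization of one of them lifts to a map $g:\mathbb P^1\to M\setminus X$. Every nearby map $\mathbb P^1\to M$ projects onto a contracted curve. These maps depend on at most four parameters: three for reparametrization and one for scaling.

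Now let $\mathcal M$ be the total space of the extension of $\mathcal O_X$ by $\Omega^1_X$ given by an ample class in $H^1(X,\Omega^1_X)$. It is a fivefold with trivial canonical bundle, and it maps to $\mathbb A^1$ with fiber $M$ over $0$. The other fibers contain no complete curve, since the ample class would have degree zero on it. So all deformations of $g$ in $\mathcal M$ stay in $M$. By [Kol, II.1.2], they depend on at least $\chi(g^*T_{\mathcal M})=5$ parameters. This is a contradiction.

**Step 3: conclusion.** The threefold $P=P_X=P_Y$ has two $\mathbb P^1$-bundle structures. If they have the same fibers, then $X\cong Y$. Otherwise neither projection contracts a fiber of the other, and both surfaces are uniruled.

For $x\in X$, consider the ruled surface $\pi_X^{-1}(x)\times_YP$. Its map to $X$ contracts the diagonal section. If this map is surjective for some $x$, then $X$ has Picard number one, and hence so does $Y$. In that case $X\cong\mathbb P^2\cong Y$.

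Suppose instead that its image is a curve $C_x$ for every $x$. Then its image in $P$ is $\pi_X^{-1}(C_x)$, which is therefore a union of fibers of $\pi_Y$. It follows that $C_{x'}=C_x$ for $x'\in C_x$. Thus the rational curves $C_x$ partition $X$, and $C_x^2=0$. A general one has negative canonical degree, so it is smooth by adjunction, and $T_X|_{C_x}=\mathcal O(2)\oplus\mathcal O$. Then $\pi_X^{-1}(C_x)$ is the Hirzebruch surface $\mathbb F_2$, and $\pi_X,\pi_Y$ give it two different fibrations. This is impossible. ∎

### 3.2. Return to characteristic zero

**Proposition 3.3.** *If $\Phi$ is pointwise at a dense set of points of $S$, then $X\cong Y$.*

*Proof.* Let $s$ be such a point. On the open set of $x\in M$ with $\Gamma(x)$ finite, each $\Phi_s\mathcal V_x$ is a shifted simple module. Split the Azumaya algebras étale locally. Over this open set, $\mathcal K_s$ is then a shifted sheaf, flat over $M$, with fibers of length one. Hence it is supported on the graph of a morphism (compare [Huy, Cor. 5.23]).

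The same holds for $\mathcal K_s'$. So $\Gamma$ has an irreducible component $W_s$ that is the closure of the graph of a birational map. It is biproper by Lemma 2.2.

By Lemma A.1, the $W_s$ have bounded degree in a fixed affine chart. They therefore belong to a family parametrized by an $S$-scheme of finite type. In such a family, the condition that the closure of a member be birational and proper over both cotangent bundles is constructible. The image in $S$ of the corresponding locus is dense and constructible, so it contains the generic point. We obtain a biproper birational map $T^*X\dashrightarrow T^*Y$ over $\mathbb C$. Now apply Proposition 3.2. ∎

## 4. The non-pointwise case

If Proposition 3.3 does not apply, we shrink $S$ so that $\Phi$ is pointwise nowhere. We assume this in §§4.1–4.2. Put $\Xi=\Gamma^t\circ\Gamma\subset M\times M$. It is symmetric and biproper. Each $\Xi(x)$ is connected, has positive dimension, and contains $x$.

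### 4.1. The exceptional surfaces

**Proposition 4.1.** *Each of $X$ and $Y$ is of one of the following types:*

- *(I) abelian or bielliptic;*
- *(II) of Kodaira dimension one, with Euler number zero;*
- *(III) a $\mathbb P^1$-bundle over an elliptic curve, with nef anticanonical class.*

*Proof.* By symmetry it suffices to treat $X$. If $\kappa(X)\ge0$ and $e(X)=0$, then $X$ has type I or II by the classification of surfaces. So assume that $e(X)\ne0$ or that $X$ has a ruling. Whenever $X$ has a ruling $\rho:X\to C$, we spread it out over $S$.

Fix $s$, and let $x$ be a geometric generic point of $M$. We claim:

$(*)$ *If $T\subset M\times M$ is biproper, then $T(x)$ contains no irreducible surface through $x$.*

Such a surface is complete, hence finite and surjective over $X_s$. It misses the zero section, because the complete set $T^t(X_s)$ does not contain $x$. The pullback of $\Omega^1_{X_s}$ to it thus has a nowhere vanishing section, so $e(X)=0$. Then $X$ has a ruling. The canonical bundle of a smooth fiber of $\rho$ is negative, so the surface consists of covectors $\xi$ with $\xi\wedge d\rho=0$. The generic point $x$ is not of this form. This proves $(*)$.

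**Step 1: a canonical curve through $x$.** Consider the irreducible biproper subsets $T\subset M\times M$ of dimension five that contain the diagonal. By $(*)$, some component of $\Xi$ is one of them. For each such $T$, the components of $T(x)$ are conjugate over $k(x)$, so they all pass through $x$.

Let $T,T'$ be two such subsets. Let $F$ be a component of $T(x)$, and let $y$ be a generic point of $F$. Then $y$ is also generic in $M$. Let $F'$ be a component of $T'(y)$. The Zariski closure of $F'$ over $\overline{k(x)}$ is irreducible, contains $F$, and lies in $(T'\circ T)(x)$. By $(*)$ it equals $F$. Therefore $T'(y)=F$.

It follows that $T$ is unique, that $T(x)=F$ is irreducible, and that $T(y)=T(x)$. By uniqueness, $T$ is symmetric and is stable under the diagonal action of $\mathbb G_m$.

**Step 2: $K_X\cdot F\le0$.** Let $\mathbb K\subset k(M)$ be the field of functions $\varphi$ with $\varphi(x)=\varphi(y)$. A function algebraic over $\mathbb K$ is constant on the irreducible curve $F$, so $\mathbb K$ is algebraically closed in $k(M)$.

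The Chow coordinates of $F$ are purely inseparable over $k(x)$. Since $T(y)=T(x)$, suitable powers of them lie in $\mathbb K$. Hence $\mathbb K$ has transcendence degree three. Moreover, $F$ is the closure of the geometric generic fiber of a rational map $q$ from $M$ to a projective model of $\mathbb K$.

The indeterminacy locus of $q$ has dimension at most two. Suppose that it contains a point $z\in F$. Then the closure of $x$ over $\overline{k(z)}$ has dimension at least two. It lies in $T(z)\subset(T\circ T)(x)$, contrary to $(*)$.

So the generic fiber of $q$ is a complete regular curve, with field of constants $\mathbb K$ and trivial dualizing sheaf. For $p\ge5$, such a generic fiber is smooth of genus one [PW, Cor. 1.8]. Thus $T_M|_F$ is an extension of trivial bundles. Its quotient $T_{X_s}|_F$ has nonnegative degree, as claimed.

**Step 3: numerical consequences.** As in Step 2 of Proposition 3.2, one coordinate of a point of $T$ lies in the zero section exactly when the other does. Remove these points and divide by $\mathbb G_m$. We obtain a complete fourfold with two maps $a,b$ to $P_{X_s}$. They are exchanged by an involution, and $a^*\zeta=b^*\zeta$.

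The geometric generic fiber of $a$ is $F$, with some multiplicity. For divisors $D,D'$ on $P_{X_s}$, compute $a^*\zeta^2\cdot a^*D\cdot b^*D'$ along $a$ and along $b$. This gives
$$(\zeta^2\cdot D)(F\cdot D')=(\zeta^2\cdot D')(F\cdot D).$$
Hence $\zeta^2\equiv cF$ for some $c\in\mathbb Q$. Also $\zeta\cdot F=0$, because $F$ misses the zero section. By (1),
$$K_X^2=e(X),\qquad -K_{X_s}\equiv c\,\pi_{X*}F.$$

The curve $F$ passes through a generic point, so it meets every effective divisor defined over $k$ nonnegatively. Recall also that a divisor on $X$ is nef if its reduction is nef.

Suppose that $c\le0$. Then $K_X$ is nef, and $K_X^2=-c\,K_X\cdot F\le0$ by Step 2. So $e(X)=0$ and $X$ has no ruling, against our assumption.

Thus $c>0$, and $-K_X$ is nef and numerically nontrivial. The equality $K_X^2=e(X)$ excludes $\mathbb P^2$. So $X$ has a ruling $\rho:X\to C$. Let $g$ be the genus of $C$. The expression $\xi\wedge d\rho$ defines an effective divisor on $P_{X_s}$ of class $\zeta+\pi_X^*(K_X-\rho^*K_C)$. Intersecting it with $cF$ gives
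$$K_X^2\le K_X\cdot\rho^*K_C=4(1-g).$$
Noether's formula gives $K_X^2=6(1-g)$, and nefness gives $K_X^2\ge0$. Therefore $g=1$ and $K_X^2=0$, so $X$ has type III. ∎

### 4.2. Abelian fibrations

**4.2.1. Presentations.** We write $X_s=(A\times Z)/G$, where $A$ is an abelian variety and $G$ is a finite group acting diagonally and freely.

In type I, $A$ is the canonical cover, $Z$ is a point, and $G$ is cyclic and acts faithfully on $H^0(A,\Omega^1)$.

In type II, every fiber of the elliptic fibration has smooth reduction. By the structure theorem for such fibrations [Ser], we can take $A$ elliptic and $Z$ a curve of genus at least two, with $G$ faithful on $Z$.

In type III, $X$ is the projectivization of a semistable bundle on an elliptic curve $E$. We take $Z=\mathbb P^1$, with $A\to E$ an étale $G$-cover and $G$ faithful on $Z$. By Atiyah's classification [At], there are three cases.

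- **(IIIa)** The bundle is stable, or it is $\mathcal O\oplus L$ with $L$ torsion. Then $G$ is $(\mathbb Z/2)^2$ or cyclic.
- **(IIIb)** The bundle is $\mathcal O\oplus L$, with $L$ of degree zero and infinite order. Then $G=\mu_n$, where $n$ is the order of $L_s$.
- **(IIIc)** The bundle is the nonsplit extension of $\mathcal O$ by $\mathcal O$. Then $G=\mathbb Z/p$ acts on $\mathbb P^1$ by translations.

In types I, II and IIIa, the presentation exists over $\mathbb C$, and we spread it out.

To justify the other two presentations, shrink $S$ so that all of $E[6]$ is rational. Then $p\equiv1\pmod3$, and $6$ divides $\#E(\mathbb F_p)$. This number is less than $2p$, so it is prime to $p$. It is also different from $p+1$, so $E_s$ is ordinary.

In type IIIb, $n$ is thus prime to $p$. It is unbounded as $s$ varies, since each condition $L_s^m\cong\mathcal O$ defines a proper closed subset of $S$. In type IIIc, $H^1(E_s,\mathcal O)$ is spanned by the class of an Artin–Schreier cover, which gives the presentation. This cover is the Verschiebung, so $A\cong E_s$.

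**4.2.2. The fibration.** Let primes denote Frobenius twists, and put $V=H^0(A',\Omega^1)$. The presentation gives a proper morphism
$$q:M=(A'\times V\times T^*Z')/G\longrightarrow B_X=(V\times T^*Z')/G.$$
The action on $V\times T^*Z'$ is faithful. Over its free locus, $q$ is smooth with fibers $A'$. We write $F_x$ for the fiber through $x$, and use the same notation for $Y$.

The ring $\mathcal O(M)=\mathcal O(B_X)$ has transcendence degree $2$, $1$, $3$ in types I, II, III respectively. By Lemma 2.4, $X$ and $Y$ have the same type among I, II, III.

**Lemma 4.2.** *There are nonempty affine open subsets of the free loci of $B_X$ and $B_Y$ whose preimages match.*

*Proof.* In types I and III, the map $B_X\to\operatorname{Spec}\mathcal O(M)$ is proper and birational, and likewise for $Y$. We take the nonvanishing loci of a suitable function in $\mathcal O(M)\cong\mathcal O(N)$.

In type II, we first show that $\Xi(F)=F$ for a general fiber $F$. The fibers for which this fails form a closed subset of $B_X$, by semicontinuity of the dimension of $q(\Xi(F))$.

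Let $\Delta\subset B_X$ be the image of $V\times Z'$. Since $\deg K_Z>0$, every complete curve in $B_X$ meets $\Delta$. Fix $u\in V/G$, and let $B_u$ and $\Delta_u$ be the fibers over $u$. Suppose that $F$ lies over $B_u$ and that $\Xi(F)\ne F$. Then $q(\Xi(F))$ is a connected complete curve in $B_u$, so it meets $\Delta_u$. Hence $q(F)$ lies in the complete set $q(\Xi(q^{-1}\Delta_u))$. This set has dimension at most one, whereas $B_u$ is a surface. This proves the claim.

Let $M^\flat$ be the open union of the fibers $F$ over the free locus with $\Xi(F)=F$. Define $N^\flat$ likewise. The set $\Gamma(M^\flat)$ is the complement of $\Gamma(M\setminus M^\flat)$, so it is open.

If $(x,y)\in\Gamma\cap(M^\flat\times N^\flat)$, then $\Gamma(x)$ is a positive-dimensional closed subset of the curve $F_y$. Thus $\Gamma(x)=F_y$, and similarly $\Gamma^t(y)=F_x$. So $\Gamma$ induces a bijection between nonempty open subsets of $B_X$ and $B_Y$. It is a homeomorphism by biproperness.

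Choose an affine open set $U_1$ on the first side, and an affine open set $U_2$ inside its partner. Then choose a nonempty principal open subset of $U_1$ inside the partner of $U_2$. By Lemma 2.4, its partner is a principal open subset of $U_2$. ∎

**4.2.3. Restriction to the fibers.** By Lemma 2.4, the two affine sets are isomorphic and $\Phi_s$ is linear over them. We may base change to any geometric point $\beta$. This gives an equivalence $\Phi_\beta$ between the categories of modules on the two fibers, compatible with pushforward to $M$ and $N$.

Let $(u,\xi)\in V\times T^*Z'$ lie over $\beta$. Choose a one-form $\omega$ on $A$ such that $d+\omega$ has $p$-curvature $u$. This is possible because the map $\omega\mapsto\omega^{(p)}-C(\omega)$, where $C$ is the Cartier operator, is surjective. Let $j:A\times Z\to X_s$ be the quotient map. By Cartier descent, the functor
$$\mathcal F\longmapsto j_*\big((\mathrm{Fr}^*\mathcal F,\nabla^{can}+\omega)\boxtimes\mathcal V_\xi\big)\tag{2}$$
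identifies coherent sheaves on $A'$ with modules on the fiber. Here $\mathcal V_\xi$ is the simple $\mathcal D_Z$-module at $\xi$, of dimension $p^{\dim Z}$. We may thus regard $\Phi_\beta$ as an equivalence $D^b(A_X')\simeq D^b(A_Y')$.

**Lemma 4.3.** *If $\Phi$ is pointwise nowhere, then $\alpha(\mathrm{pt})\notin\mathbb Q\,\mathrm{pt}$.*

*Proof.* Let $\beta$ be a closed point, and let $\mathcal P$ be the image under $\Phi_\beta$ of a skyscraper sheaf. We claim that $\mathcal P$ is a shifted sheaf. On an elliptic curve, this holds because $\mathcal P$ is indecomposable.

On an abelian surface, the spectral sequence for Ext gives, as in [BM, §2],
$$\sum_i\dim\mathrm{Ext}^1(\mathcal H^i\mathcal P,\mathcal H^i\mathcal P)\le\dim\mathrm{Ext}^1(\mathcal P,\mathcal P)=2.$$
Each summand is even, by Riemann–Roch and Serre duality. It is positive if $\mathcal H^i\mathcal P\neq0$, because no nonzero sheaf is invariant under both translations and $\mathrm{Pic}^0$. This proves the claim.

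The support of $\mathcal P$ has positive dimension. So the corresponding sheaf on $Y_s$ has positive rank, or else has positive degree against an ample class. ∎

### 4.3. Convolution

Let $Y=(A\times Z)/G$ be a presentation over $\mathbb C$, with quotient map $j$. The linear parts of the action make $G$ act on $A$ and $\widehat A$ by group automorphisms.

**Lemma 4.4.** *In each of the following cases, there is a dg autoequivalence $\Psi$ of $\mathbf D(Y)$ with $v(\Psi_s\mathcal V_y)=p^2w$.*

1. *$A$ is elliptic and $w=(0,m[A],1)$, where $m\in\mathbb Z$ and $[A]=j_*[A\times\{z\}]$.*
2. *$Y$ is bielliptic and $w=j_*(\ell^2/2,\ell,1)$, where $\ell\in\mathrm{NS}(A)^G$.*

*Proof.* Let $\mathcal E\in D^b(A)$, and let $\mathcal P$ be a complex of $\mathcal D$-modules on $A\times Z$. The translates of $\mathcal P$ form a complex of $\mathcal O_A\boxtimes\mathcal D$-modules. Tensor it with $\mathcal E$ and push forward along the first factor. The result is a complex $\mathcal E*\mathcal P$ of $\mathcal D$-modules, whose underlying $\mathcal O$-module is the usual convolution.

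This is an action of the convolution category $D^b(A)$. It commutes with $\operatorname{Ind}$, so it preserves coherence. A $G$-equivariant $\mathcal E$ acts on equivariant modules, that is, on $\mathbf D(Y)$.

Let $\mathcal N$ be a $G$-invariant line bundle on $\widehat A$, linearized by rigidifying it at the origin. Let $\mathcal E$ be its Fourier–Mukai transform, shifted by $\dim A$. The transform takes tensor products to convolutions [Muk], so $\mathcal E$ is invertible under convolution. It defines an autoequivalence $\Psi$ with
$$v(\Psi_s\mathcal V_y)=p^2\,v\big(j_*(\mathcal E\boxtimes\mathcal O_z)\big).$$

In case 1, take $\mathcal N=\mathcal O(-m\cdot0)$. Then $\mathcal E$ has rank $m$ and degree $1$.

In case 2, $(\ell^2/2,\ell,1)$ is the transform of $e^{\hat\ell}$ for a class $\hat\ell\in\mathrm{NS}(\widehat A)^G$. We need an invariant line bundle in this class. Its symmetric line bundles correspond to the quadratic refinements $Q$ of $\hat\ell$ on $H_1(\widehat A,\mathbb F_2)$. Let $g$ generate $G$. The linear form $Q\circ g-Q$ vanishes on $\ker(g-1)$, so it equals $\lambda\circ(g-1)$ for some linear form $\lambda$. Then $Q-\lambda$ is an invariant refinement. ∎

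### 4.4. The reconstruction theorem

**Theorem 4.5.** *Under the hypotheses of Theorem 1.1, $X\cong Y$.*

*Proof.* By Proposition 3.3, we may assume that $\Phi$ is pointwise nowhere.

Suppose that, possibly after shifting $\Phi$, the class $\alpha(\mathrm{pt})$ is one of the classes $w$ of Lemma 4.4. Then the map of Lemma 2.5 for $\Psi^{-1}\Phi$ sends $\mathrm{pt}$ to $\mathrm{pt}$. By Lemma 4.3, $\Psi^{-1}\Phi$ is pointwise at a dense set of points, and Proposition 3.3 gives $X\cong Y$. In each case below, we either reach this situation or conclude directly.

**Types II and III.** Write $[A_X]=\nu_Xf_X$, where $f_X\in\mathrm{NS}(X)$ does not depend on $s$. In types II and IIIa, take $\nu_X=1$. In types IIIb and IIIc, let $f_X$ be the class of a section of square zero; then $\nu_X$ is $n$ and $p$ respectively. Do the same for $Y$.

The functor (2) sends a sheaf of rank $r$ and degree $d$ to a module of class $(0,pr[A],p^2d)$. Since $\Phi_\beta$ is an equivalence, $\alpha$ maps the lattice with basis $p\nu_Xf_X,\ p^2\mathrm{pt}$ onto the lattice with basis $p\nu_Yf_Y,\ p^2\mathrm{pt}$. Write
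$$\alpha(f_X)=\alpha_{11}f_Y+\alpha_{21}\mathrm{pt},\qquad\alpha(\mathrm{pt})=\alpha_{12}f_Y+\alpha_{22}\mathrm{pt}.$$
The rational numbers $\alpha_{ij}$ do not depend on $s$, and $\alpha_{12}\ne0$ by Lemma 4.3. For every $s$,
$$\begin{pmatrix}\alpha_{11}\nu_X/\nu_Y&\alpha_{12}\,p/\nu_Y\\ \alpha_{21}\nu_X/p&\alpha_{22}\end{pmatrix}\in GL_2(\mathbb Z).\tag{3}$$

If $Y$ has type IIIb, then $\nu_Y$ is prime to $p$ and unbounded. The upper right entry then cannot always be an integer. So $Y$ does not have type IIIb, and by symmetry neither does $X$. Thus $\nu_X,\nu_Y\in\{1,p\}$. Taking determinants in (3) for large $p$ gives $\nu_X=\nu_Y$.

If both equal $p$, then both surfaces have type IIIc, over elliptic curves $E_X$ and $E_Y$. Derived equivalent elliptic curves over an algebraically closed field are isomorphic [AKW]. So $\Phi_\beta$ gives $E_{X,s}\cong E_{Y,s}$ for every $s$. The two $j$-invariants are therefore equal. A surface of type IIIc is determined by its base curve, so $X\cong Y$.

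If both equal $1$, then (3) for infinitely many $p$ gives $\alpha_{21}=0$, $\alpha_{22}=\pm1$ and $\alpha_{12}\in\mathbb Z$. After a shift, $\alpha(\mathrm{pt})$ is as in Lemma 4.4(1).

**Type I.** Since $b_1(X)=b_1(Y)$, the surfaces are both abelian or both bielliptic. In the first case, $X\cong Y$ by Arinkin's theorem [Fav]. Assume that they are bielliptic.

For either surface, $j_*$ identifies $\mathbb Q\oplus\mathrm{NS}(A)^G_{\mathbb Q}\oplus\mathbb Q$ with $\Lambda$. The space $\mathrm{NS}(A)^G_{\mathbb Q}$ does not grow under reduction, since $b_2=2$. In these coordinates, (2) sends a class $(r,c,\chi)$ with $c$ invariant to $(r,pc,p^2\chi)$.

Take $\beta$ to be a geometric generic point. An element of the Galois group of $k(B_X)$ moves the chosen point $u\in V$ by an element of $G$. By (2), it acts on the numerical Grothendieck group of the fiber through that element. On each side, the Galois group surjects onto $G$.

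The equivalence $\Phi_\beta$ is defined over $k(B_X)=k(B_Y)$, so it commutes with these actions. Hence the classes
$$(r,c,\chi)=\Phi_\beta(1,0,0),\qquad(r',c',\chi')=\Phi_\beta(0,0,1)$$
are invariant. Write $\alpha(\mathrm{pt})=(r_0,\ell,\chi_0)$. Lemma 2.5 gives
$$(r,pc,p^2\chi)=\alpha(1,0,0),\qquad(r',pc',p^2\chi')=p^2(r_0,\ell,\chi_0).$$

The class $(r,c,\chi)$ is integral, so for large $p$ the first equation forces $c=0$ and $\chi=0$. Since $\Phi_\beta$ preserves the Euler form, $r\chi'=1$. After a shift, $\chi_0=\chi'=1$.

The class $(r',c',\chi')=(p^2r_0,p\ell,1)$ is isotropic, so $r_0=\ell^2/2$. It is integral, so $\ell$ is integral in $H^2(A,\mathbb Q_l)$ for every prime $l\ne p$. Using two values of $p$, we find $\ell\in\mathrm{NS}(A)^G$. Thus $\alpha(\mathrm{pt})$ is as in Lemma 4.4(2). ∎

### 4.5. Relation to earlier works

**4.5.1. Relation to [Fav].** We use Arinkin's theorem only after proving that both surfaces are abelian. His proof rests on the Fourier transform of Laumon and Rothstein. Under that transform, the convolutions of §4.3 become tensor products with line bundles; see [PR] for related transforms.

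**4.5.2. Relation to [Tik], [Kon] and [Bit].** In [Tik], the isomorphism of cotangent bundles is read off from the centers. For most projective surfaces the global center is too small for this, and we use the $p$-support of the kernel instead. Kontsevich [Kon] introduced $p$-supports. Lemma A.1 adapts Bitoun's degree estimate for holonomic modules [Bit] to a module that need not be holonomic. The splitting (2) is the standard one from [BB] and [OV].

**4.5.3. Geometric methods.** The study of a kernel through the dimensions of the fibers of its support follows [BM] and [Kaw]. The deformation count in Proposition 3.2 is a form of Ran's estimate for rational curves in symplectic manifolds [Ran]. Step 1 of Proposition 4.1 is modeled on Campana's quotient by chains of cycles [Cam].

## 5. Consequences

**Corollary 5.1 (The range of Orlov's conjecture).** *Smooth projective complex varieties of dimension $n$ are all determined by their categories $\mathbf D$ if and only if $n\le2$.*

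*Proof.* Theorem 4.5 is the case $n=2$. If curves $C,C'$ have equivalent categories, then so do $C\times\mathbb P^1$ and $C'\times\mathbb P^1$, by §2.1. These surfaces are then isomorphic, so $C\cong C'$.

For $n\ge3$ we use the classical Radon transform, in the variant studied in [DE]. Let $\mathcal W$ be a vector bundle of rank three on $\mathbb P^1$. Let $\iota$ be the inclusion of the complement of the incidence divisor in $\mathbb P(\mathcal W)\times_{\mathbb P^1}\mathbb P(\mathcal W^\vee)$.

Consider the composition of the kernels $\iota_!\mathbb C$ and $R\iota_*\mathbb C$, in either order. Its stalk at two distinct points of a fiber is $H^*(\mathbb A^2,\mathbb A^1)=0$. Along the diagonal, it is the constant sheaf $H_c^*(\mathbb A^2)$. The corresponding $\mathcal D$-module kernels are therefore inverse up to a shift. The resulting equivalence preserves compact objects, so $\mathbf D(\mathbb P(\mathcal W))\simeq\mathbf D(\mathbb P(\mathcal W^\vee))$.

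Take $\mathcal W=\mathcal O\oplus\mathcal O\oplus\mathcal O(1)$. One of the two threefolds is the blow-up of $\mathbb P^3$ along a line, which is Fano. The other contains a curve with normal bundle $\mathcal O(-1)^{\oplus2}$, so it is not Fano. Their products with $\mathbb P^{n-3}$ give examples in every dimension $n\ge3$. ∎

In particular, non-isomorphic Fourier–Mukai partners among K3 or elliptic surfaces never have equivalent derived categories of coherent $\mathcal D$-modules.

## Appendix A. Degrees of $p$-supports

Choose a product $U\subset X\times Y$ of nonempty affine open sets with étale coordinates, and spread it out. Let $t_1,\dots,t_m$ generate $\mathcal O(U)$, and let $\partial_1,\dots,\partial_4$ be the coordinate vector fields. The central elements $t_i^p,\partial_j^p$ embed $T^*U_s$ in an affine space.

**Lemma A.1.** *After shrinking $S$, the four-dimensional irreducible components of $\Gamma\cap T^*U_s$ have degrees bounded independently of $s$.*

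*Proof.* Give each $t_i$ degree $1$ and each $\partial_j$ degree $w$. Here $w$ exceeds the degrees of chosen polynomials in the $t_i$ that express the functions $\partial_j(t_i)$. The associated graded ring of differential operators is then a quotient of a weighted polynomial ring.

Let $\mathcal H$ be one of the finitely many cohomology modules of $\mathcal K$ on $U$, with a good filtration. The module $\operatorname{gr}\mathcal H$ has a finite filtration whose quotients are shifted graded domains. Shrink $S$ so that these quotients are flat with geometrically integral fibers, and so that $\operatorname{gr}$ commutes with reduction.

A graded submodule of $\operatorname{gr}\mathcal H_s$ of dimension at most four contributes nothing to the quotients of dimension greater than four. Hence there is a constant $c$, independent of $s$, with the following property. Every submodule $\mathcal T\subset\mathcal H_s$ of Gelfand–Kirillov dimension at most four satisfies, for the induced filtration,
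$$\limsup_{n\to\infty}\ n^{-4}\dim\mathcal T_n\le c.$$

Let $W$ be a four-dimensional component of the support of $\mathcal H_s$, of degree $\delta$. Let $\mathcal T$ be the submodule annihilated by the ideal of $W$. It is finite over $\mathcal O(W)$, so it has Gelfand–Kirillov dimension at most four. Its generic fiber is a nonzero module over a central simple algebra of degree $p^4$. Therefore $\mathcal T$ contains a free $\mathcal O(W)$-module of rank $p^4$.

The coordinates on $W$ have filtration degree at most $pw$. It follows that
$$\dim\mathcal T_n\ \ge\ p^4\,\frac{\delta}{24}\Big(\frac n{pw}\Big)^4-O(n^3).$$
Thus $\delta\le24\,w^4c$. ∎

## References

[AKW] B. Antieau, D. Krashen, M. Ward, *Derived categories of torsors for abelian schemes*, Adv. Math. 306 (2017).

[At] M. F. Atiyah, *Vector bundles over an elliptic curve*, Proc. London Math. Soc. 7 (1957).

[BB] R. Bezrukavnikov, A. Braverman, *Geometric Langlands correspondence for D-modules in prime characteristic: the GL(n) case*, Pure Appl. Math. Q. 3 (2007).

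[Bia] A. Białynicki-Birula, *Some theorems on actions of algebraic groups*, Ann. of Math. 98 (1973).

[Bit] T. Bitoun, *On the p-supports of a holonomic D-module*, Invent. Math. 215 (2019).

[BK] A. Belov-Kanel, M. Kontsevich, *Automorphisms of the Weyl algebra*, Lett. Math. Phys. 74 (2005).

[BM] T. Bridgeland, A. Maciocia, *Complex surfaces with equivalent derived categories*, Math. Z. 236 (2001).

[BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).

[BO] A. Bondal, D. Orlov, *Reconstruction of a variety from the derived category and groups of autoequivalences*, Compositio Math. 125 (2001).

[Cam] F. Campana, *Coréduction algébrique d'un espace analytique faiblement kählérien compact*, Invent. Math. 63 (1981).

[CNS] A. Canonaco, A. Neeman, P. Stellari, *Uniqueness of enhancements for derived and geometric categories*, Forum Math. Sigma 10 (2022).

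[DE] A. D'Agnolo, M. Eastwood, *Radon and Fourier transforms for D-modules*, Adv. Math. 180 (2003).

[Fav] D. Favero, *Reconstruction and finiteness results for Fourier–Mukai partners*, Adv. Math. 230 (2012); arXiv:0712.0201.

[Huy] D. Huybrechts, *Fourier–Mukai transforms in algebraic geometry*, Oxford, 2006.

[Kaw] Y. Kawamata, *D-equivalence and K-equivalence*, J. Differential Geom. 61 (2002).

[KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge, 1998.

[Kol] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[Kon] M. Kontsevich, *Holonomic D-modules and positive characteristic*, Jpn. J. Math. 4 (2009).

[Lur] J. Lurie, *Spectral algebraic geometry*, 2018.

[Muk] S. Mukai, *Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves*, Nagoya Math. J. 81 (1981).

[OV] A. Ogus, V. Vologodsky, *Nonabelian Hodge theory in characteristic p*, Publ. Math. IHÉS 106 (2007).

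[PR] A. Polishchuk, M. Rothstein, *Fourier transform for D-algebras, I*, Duke Math. J. 109 (2001).

[PW] Zs. Patakfalvi, J. Waldron, *Singularities of general fibers and the LMMP*, Amer. J. Math. 144 (2022); arXiv:1708.04268.

[Ran] Z. Ran, *Hodge theory and deformations of maps*, Compositio Math. 97 (1995).

[Ser] F. Serrano, *Isotrivial fibred surfaces*, Ann. Mat. Pura Appl. 171 (1996).

[Tik] A. Tikaradze, *On the isomorphism problem for the rings of differential operators on smooth affine varieties*, arXiv:1811.00182.

[Toë] B. Toën, *The homotopy theory of dg-categories and derived Morita theory*, Invent. Math. 167 (2007).
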